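\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{question}{Question}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\rot{\operatorname{rot}}
\newcommand\tr{\operatorname{tr}}
\newcommand\ev{\operatorname{ev}}

\title[PL circle homeomorphisms which compute]{Piecewise linear homeomorphisms
of the circle which compute under renormalization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda>1$ be a rational number which is not an integer, and consider the
piecewise linear homeomorphisms of $\R/\Z$ which preserve the rational points
and have slopes in $\lambda^{\Z}$. We show that their rotation numbers include
every quadratic irrational and also transcendental numbers, and that it is
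undecidable whether such a map has finite order or rational rotation number.
This disproves a conjecture of Belk, Hyde and Moore, who realized $\sqrt2-1$
for $\lambda=\frac32$. It also shows that reachability is undecidable for
one-dimensional piecewise affine maps, and that the group $F_\lambda$ does not
embed into Thompson's group $F$.
\end{abstract}

\maketitle

The rotation number $\rot(f)$ of an orientation preserving homeomorphism $f$ of
$S^1=\R/\Z$ is the class modulo $1$ of $\lim_k \widetilde f^k(0)/k$, where
$\widetilde f$ is any lift of $f$. By a theorem of Poincar\'e, it is rational
exactly when $f$ has a periodic point. For a rational $\lambda>1$, write
$G_\lambda$ for the group of orientation preserving piecewise linear
homeomorphisms of $S^1$ which send rationals to rationals and have all slopes in
$\lambda^{\Z}$. The following theorem is due to Ghys and Sergiescu \cite{GS} in
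the dyadic case, and to Calegari \cite{Calegari}, Kleptsyn and Liousse (see
\cite{Liousse,BHM}) in general.

\begin{thm}\label{integer}
If $\lambda$ is an integer, then every element of $G_\lambda$ has rational
rotation number.
\end{thm}

With two multiplicatively independent slopes, ratios of logarithms occur as
rotation numbers \cite{Bosh,Liousse}. Calegari asked what happens in between,
when $\lambda$ is rational but not an integer. Belk, Hyde and Moore answered
with an example.

\begin{thm}\cite{BHM}\label{example}
Some element of $G_{3/2}$ has rotation number $\sqrt2-1$.
\end{thm}

\noindent
Their computer searches produced quadratic irrationals for many other values of
$\lambda$, but not for all of the values tried, and they report further examples
for $\lambda=\frac72$ due to R.~Wan. They asked whether the conclusion of Theorem
\ref{integer} holds for some nonintegral $\lambda$ \cite[Question 1]{BHM}. They
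also conjectured that rotation numbers in $G_\lambda$ are always algebraic of
degree at most $2$ \cite[Conjecture 1]{BHM}.

We answer the question in the negative and show that the conjecture fails for
every nonintegral $\lambda$.

\begin{thm}\label{main}
Let $\lambda>1$ be rational and not an integer.
\begin{enumerate}
\item\label{quad} Every quadratic irrational in $(0,1)$ is the rotation number
of an element of $G_\lambda$.
\item\label{trans} Some element of $G_\lambda$ has transcendental rotation
number.
\item\label{undec} There is a computable sequence $(f_i)$ in $G_\lambda$, with a
bounded number of breakpoints, such that $f_i$ has finite order if the $i$th
Turing machine halts and has irrational rotation number otherwise.
\end{enumerate}
\end{thm}

The \emph{reachability problem} asks, for a piecewise affine map $f$ with
rational data and rational points $s,t$, whether $t$ is in the forward orbit of
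$s$. Koiran, Cosnard and Garzon \cite{KCG} proved it undecidable in dimension
two and left dimension one open; see \cite{GKO,VW} for the later history.
Ghahremani, Kelmendi and Ouaknine \cite{GKO} proved it decidable for injective
maps with two pieces. In (\ref{undec}), the forward orbit of $f_i(0)$ contains
$0$ if and only if the $i$th machine halts. This gives the following.

\begin{cor}
Reachability is undecidable for piecewise affine maps of $[0,1)$, even for
bijections with a bounded number of pieces and slopes in $(\frac32)^{\Z}$.
\end{cor}

The proof of Theorem \ref{main} uses a class of homeomorphisms on which
renormalization is a linear recurrence. Geometric solutions of the recurrence
give (\ref{quad}). For (\ref{trans}) and (\ref{undec}) we make the recurrence
run a counter machine. At the end of the article we apply the theorem to two
group theoretic questions from \cite{BHM}.

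Throughout, $\lambda=p/q$ with $p>q\ge2$ relatively prime, and
\[
A:=\Z[\tfrac1{pq}],\qquad c:=(p-q)^2(p+q).
\]
Note that $c$ is prime to $pq$ and that $\lambda<pq$. If $P$ is a statement,
$[P]$ is $1$ when $P$ holds and $0$ otherwise.

\subsection*{Rotation numbers from a linear recurrence}

The construction in this section is a version, for foliations of the torus, of
the multitwist constructions of Thurston \cite{Thurston} and Penner
\cite{Penner}; Thurston's was extended to dilation surfaces by Wang \cite{Wang}.
Piecewise constant line fields on surfaces were related to piecewise affine maps
by Asarin and Schneider \cite{AS}. We will not need results from these papers.

Let $\Omega$ be a $d\times d$ matrix with positive entries and define $\Omega^*$
by $\Omega^*_{ji}=1/\Omega_{ij}$. Let $x,y\in\R^d$ with $x\ge0$ and $y>0$
coordinatewise, and put $|y|=\sum y_j$. Tile $\R$ periodically, starting at $0$,
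by intervals of lengths $y_1,\dots,y_d$. Let $\psi_i$ be the homeomorphism of
$\R$ which fixes $0$ and has slope $\Omega_{ij}$ on the $j$th tile of each
period. Set
\[
\varphi_i(t):=\psi_i^{-1}(\psi_i(t)+x_i),\qquad
\Phi:=\varphi_d\circ\dots\circ\varphi_1 .
\]
Since $\psi_i(t+|y|)=\psi_i(t)+(\Omega y)_i$, each $\varphi_i$ commutes with
translation by $|y|$. Let $f(\Omega,x,y)$ be the homeomorphism of $S^1$ with
lift $t\mapsto\Phi(|y|t)/|y|$, and let $\rho(\Omega,x,y)\ge0$ be the translation
number of this lift. The homeomorphism has at most $2d^2$ breakpoints. It is in
$G_\lambda$ if $x$ and $y$ are rational and the entries of $\Omega$ are powers
of $\lambda$.

Given square matrices $M_0,M_1$, a \emph{solution} for $(M_0,M_1)$ consists of
positive vectors $x_0,x_1,\dots$ and nonzero diagonal matrices $D_1,D_2,\dots$
with nonnegative integer entries such that
\begin{equation}\label{rec}
x_{k-1}=D_k\,M_{k\bmod 2}\,x_k+x_{k+1}\qquad(k\ge1).
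\end{equation}
We also allow \emph{terminating} solutions, which stop with a last vector
$x_{k+1}=0$.

\begin{prop}\label{cf}
Given a solution for $(\Omega,\Omega^*)$, let $f=f(\Omega,x_1,x_0)$. If the
solution terminates, then $f$ has finite order. Otherwise $\rot(f)$ has
continued fraction expansion $[0;\tr D_1,\tr D_2,\dots]$.
\end{prop}

\begin{proof}
Adding $(\Omega y)_i$ to $x_i$ adds $|y|$ to $\varphi_i$. So if $D$ is diagonal
with nonnegative integer entries, replacing $x$ by $x+D\Omega y$ leaves
$f(\Omega,x,y)$ unchanged and adds $\tr D$ to $\rho(\Omega,x,y)$.

Now let $x,y>0$. Tile the plane periodically by rectangles of width $x_i$ and
height $y_j$, and foliate it by the increasing curves which have slope
$1/\Omega_{ij}$ in the rectangles of type $(i,j)$. The leaf through $(0,t)$
passes through $(k|x|,\Phi^k(t))$. Hence the leaves have asymptotic slope
$\rho(\Omega,x,y)|y|/|x|$, and $f(\Omega,x,y)$ has finite order if and only if
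some nonzero element of $|x|\Z\times|y|\Z$ preserves every leaf. Exchanging the
axes gives the foliation of $(\Omega^*,y,x)$. Thus
$\rho(\Omega,x,y)\rho(\Omega^*,y,x)=1$, and $f(\Omega,x,y)$ has finite order if
and only if $f(\Omega^*,y,x)$ does.

Let $\Omega_k$ be $\Omega$ for even $k$ and $\Omega^*$ for odd $k$, and let
$f_k$ and $\rho_k$ belong to the triple $(\Omega_k,x_{k+1},x_k)$. By the above,
$\rho_{k-1}=1/(\tr D_k+\rho_k)$, and $f_{k-1}$ has finite order if $f_k$ does.
If $x_{k+1}=0$, then $f_k$ is the identity. Both assertions follow.
\end{proof}

For instance, take
$\Omega=\left(\begin{smallmatrix}3/2&1\\1&3/2\end{smallmatrix}\right)$ and
$D_k=I$, and let the $x_k$ be $(1,1)$ times
$1,\frac12,\frac16,\frac1{12},\frac1{36},\dots$. The rotation number is
$[0;2,2,\dots]=\sqrt2-1$, as in Theorem \ref{example}.

\subsection*{Sums of powers of $\lambda$}

We next show that $(\Omega,\Omega^*)$ can imitate any pair of matrices whose
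entries are divisible by $c$, comparable in size, and large relative to their
denominators.

\begin{lem}\label{digits}
There is a constant $C_\lambda>0$ with the following property. Let $K\ge1$ be an
integer, $N\in c\Z$ and $u,v\in c(pq)^{-K}\Z$. If
\[
N\ge C_\lambda\lambda^K\qquad\text{and}\qquad 2N\le u,v\le\lambda^KN/4,
\]
then there are integers $e_1,\dots,e_N$ with $\sum\lambda^{e_i}=u$ and
$\sum\lambda^{-e_i}=v$.
\end{lem}

\begin{proof}
Consider real Laurent polynomials $P(X)$ with exponents in $[-K,K+2]$, and put
$\ev P=(P(\lambda),P(\lambda^{-1}),P(1))$. We need $\ev P=(u,v,N)$ for some $P$
with nonnegative integer coefficients. The polynomials
\[
(X-1)(pX-q),\qquad (X-1)(qX-p),\qquad (pX-q)(qX-p)
\]
evaluate to $(c/q^2,0,0)$, $(0,c/p^2,0)$ and $(0,0,-(p-q)^2)$. The $\lambda^i$
with $|i|\le K$ generate the group $(pq)^{-K}\Z$. Hence $\ev P_1=(u,v,N)$ for
some $P_1$ with integer coefficients.

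Let $H=(X-1)(pX-q)(qX-p)$, let $C_0$ be the sum of the absolute values of its
coefficients, and let $P_0=C_0\sum_{i=-K}^{K+2}X^i$. Choose $C_\lambda$ so that,
for all $K$, the entries of $\ev P_0$ are at most $C_\lambda\lambda^K/2$. Then
$(u',v',N'):=(u,v,N)-\ev P_0$ has $N'>0$ and
$(u'/N',v'/N')\in[1,\lambda^K/2]^2$. This square lies in the triangle with
vertices $(1,1)$, $(\lambda^K,\lambda^{-K})$ and $(\lambda^{-K},\lambda^K)$.
Adding nonnegative multiples of $1,X^K,X^{-K}$ to $P_0$ therefore gives a $P_2$
with $\ev P_2=(u,v,N)$ whose $2K+3$ coefficients are all at least $C_0$.

Now $P_2=P_1+HR$ for a real Laurent polynomial $R$ with exponents in
$[-K,K-1]$. Rounding the coefficients of $R$ to integers changes each
coefficient of $P_1+HR$ by at most $C_0$, and so yields the required $P$.
\end{proof}

Call $(M_0,M_1)$ \emph{$N$-realizable} if $N\in c\Z$ and, for some $K\ge1$ with
$N\ge C_\lambda\lambda^K$, all entries of $M_0$ and $M_1$ lie in
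$c(pq)^{-K}\Z\cap[2N,\lambda^KN/4]$.

\begin{prop}\label{realize}
Let $(M_0,M_1)$ be $N$-realizable. For each rational solution there is an
$f\in G_\lambda$ which has finite order if the solution terminates, and
otherwise satisfies
\[
\rot(f)=[0;N\tr D_1,N\tr D_2,\dots].
\]
It is computable from $x_0$ and $x_1$, and its number of breakpoints is bounded
independently of the solution.
\end{prop}

\begin{proof}
By Lemma \ref{digits} there are integers $e(i,j,t)$, for $t\in\Z/N\Z$, with
$\sum_t\lambda^{e(i,j,t)}=(M_0)_{ij}$ and
$\sum_t\lambda^{-e(i,j,t)}=(M_1)_{ji}$. Put
$\Omega_{(i,s),(j,t)}=\lambda^{e(i,j,s+t)}$. On vectors whose $(i,s)$ entry
depends only on $i$, the matrices $\Omega$ and $\Omega^*$ act as $M_0$ and
$M_1$. Repeat each entry of $x_k$ and each diagonal entry of $D_k$ exactly $N$
times, and apply Proposition \ref{cf}.
\end{proof}

\subsection*{Every quadratic irrational is a rotation number}

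We now prove Theorem \ref{main}(\ref{quad}). If $f\in G_\lambda$ has a lift
$\widetilde f$ with translation number $\rho$, and $i,j,l$ are integers with
$l>0$, then $t\mapsto(\widetilde f^{\,i}(lt)+j)/l$ lifts an element of
$G_\lambda$ with rotation number $(i\rho+j)/l$. So it is enough to realize one
irrational in $\Q(\sqrt a)$ for each nonsquare integer $a>0$.

Write $a=a'a''$, where $a'$ divides some power $(pq)^{i_0}$ and $a''$ is prime
to $pq$. Take a solution of Pell's equation $X^2-ac^2Y^2=1$ with $Y$ large, and
set $N=2cY$, so that $aN^2+4=(2X)^2$. Let $Q=(pq)^i$ be least such that
$Q\equiv1\pmod{ca''}$ and $Q-Q^{-1}\ge2aN$. Then $Q/N$ is bounded as
$Y\to\infty$. Consider the $1\times1$ matrices
\[
M_0=Q-Q^{-1},\qquad M_1=M_0/a .
\]
With $K=i+i_0$, both lie in $c(pq)^{-K}\Z$. Since $1<\lambda<pq$, we have
$\lambda^K=o(N)$ and $M_0=o(\lambda^KN)$. Thus $(M_0,M_1)$ is $N$-realizable
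when $Y$ is large.

A solution is given by $x_k=Q^{-k}$, with $D_k=a$ for odd $k$ and $D_k=1$ for
even $k$. The resulting rotation number $\rho=[0;aN,N,aN,N,\dots]$ satisfies
$a\rho^2+aN\rho-1=0$. The discriminant is $a(2X)^2$, so $\rho$ is an irrational
element of $\Q(\sqrt a)$. \qed

\subsection*{Counters and timers}

A \emph{counter machine} has finitely many states and counters
$\zeta_1,\dots,\zeta_r$ holding nonnegative integers. In one step, depending on
its state and on which counters vanish, it either halts or else changes state
and changes at most one counter by $\pm1$. There is a counter machine which
halts, on an input computable from $i$, if and only if the $i$th Turing machine
halts \cite{Minsky}. We allow some of the instructions to be marked as
\emph{signals}.

A different model is better suited to (\ref{rec}). A configuration of a
\emph{timer machine} consists of one of finitely many \emph{control states}
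$\sigma$, an integer $L\ge1$, and integers $t_0,\dots,t_r\ge0$ of which at most
one is zero. If $t_j=0$, we say that timer $j$ \emph{rings} and set $\chi=j$; if
no timer rings, we set $\chi=\varnothing$. The pair $e=(\sigma,\chi)$ is a
\emph{move}. The machine assigns to every move a next control state and
\emph{speeds} $d_0,\dots,d_r\in\{1,2,3\}$. One \emph{tick} passes to the next
control state and does the following, in order:
\begin{itemize}
\item the ringing timer, if there is one, is set to $L$;
\item if $\chi=0$, then $L$ is increased by $1$;
\item each $t_j$ is decreased by $d_j$.
\end{itemize}
Some moves are marked as signals. Some are marked as halting; these have all
speeds $1$ and end the run. A run is \emph{legal} if each of its ticks produces
a configuration.

\begin{lem}\label{timers}
Each counter machine is simulated by legal runs of a timer machine, whose
initial configuration is computable from the input. Step $i\ge0$ of the counter
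machine corresponds to a round of $L_0+i$ ticks, where $L_0$ is the initial
value of $L$. If the step halts or signals, so does the first tick of the round,
and no other ticks halt or signal.
\end{lem}

\begin{proof}
At the start of a round, $t_0=0$ and $t_j=\sum_{i=1}^{j}(\zeta_i+2)<L$ for
$j\ge1$. The control state records the state of the counter machine and which
counters vanish. Let $\zeta_j'$ and $t_j'$ be the values after the next step.
The first tick, numbered $0$, uses $d_0=1$ and $d_j=2+t_j-t_j'$ for $j\ge1$. The
other ticks of the round use speed $1$ throughout.

Timer $j\ge1$ then rings at tick $t_j'-1$, and timer $0$ next rings at tick $L$.
We have $1\le t_1'-1<\dots<t_r'-1<L$, so the run is legal. At the start of tick
$L$, timer $j$ shows $(L+1)-(L-t_j'+1)=t_j'$, which is less than $L+1$ as
required. Finally, $\zeta_1'=0$ if and only if timer $1$ rings one tick after
timer $0$, and for $j\ge2$, $\zeta_j'=0$ if and only if timer $j$ rings two
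ticks after timer $j-1$. A finite control can record this for the next round.
\end{proof}

\subsection*{A recurrence which runs a timer machine}

This section is devoted to the following proposition.

\begin{prop}\label{machine}
For every timer machine there are an $N$-realizable pair $(M,M)$, an integer $h$
and an $h$-periodic sequence $(\bar a_k)$ of positive integers with the
following properties. Each legal run gives a rational solution for $(M,M)$, with
$x_0,x_1$ computable from the initial configuration. If the run halts, the
solution terminates. If not, the solution is infinite, $\tr D_k$ is bounded, and
$\tr D_k\ne\bar a_k$ exactly when $k\in\{hi+1,hi+3\}$ for some signalling tick
$i\ge0$.
\end{prop}

As in \cite{KCG}, integers will be stored as exponents. We hold $1-\nu^L$ and
the $\nu^{t_j}$ for a small $\nu$, so that resetting a ringing timer is the
linear operation $1-(1-\nu^L)=\nu^L$. There are three further ingredients. To
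make one matrix serve at all times, we use pairs of coordinates which differ
only at one stage of one move. To keep the denominators of the matrix small, we
spread each tick over $h$ terms of the recurrence. To make its entries divisible
by $c$, we keep track of all coordinates modulo an integer $n$.

\smallskip\noindent\emph{Constants.}
Fix a negative power $\gamma$ of $pq$ with $\gamma^{-1}\equiv1\pmod{c^2}$. Fix
an integer $n\ge1$ prime to $pq$ such that
\begin{equation}\label{n}
\frac{n}{\kappa-\gamma^2\kappa'}\in2c^2A\quad\text{whenever }
\kappa,\kappa'\in\{0,1,2,3,4,3\gamma^2,3\gamma^2+1\},\
\kappa\ne\gamma^2\kappa'.
\end{equation}
In particular $n\in 2c^2A$. Fix an even $h\ge20$ with
\begin{equation}\label{h}
\lambda^{h/2+8}<(pq)^{h/2-1}.
\end{equation}
Let $\theta$ be a large power of $pq$ with $\theta\equiv1\pmod{n^2}$, and put
\[
\eps=\theta^{-1},\qquad\delta=\gamma^2\eps^h,\qquad\nu=\eps^{2h}.
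\]
The value of $\theta$ is chosen last. Implied constants depend on neither
$\theta$ nor the run.

\smallskip\noindent\emph{Stages and forms.}
The \emph{stages} are the control states, which have \emph{level} $0$, and the
pairs $(e,l)$ with $e$ a move and $1\le l<h$, which have level $l$. A move
$e=(\sigma,\chi)$ passes from $\sigma$ through $(e,1),\dots,(e,h-1)$ to its next
control state. A run thus gives a sequence of stages $s_0,s_1,\dots$, in which
tick $i$ begins at $s_{hi}$.

Each stage has variables $m,v_0,\dots,v_r$; we also write $v_*$ for $m$. During
a move they are carried over unchanged from one stage to the next, with three
exceptions:
\begin{align*}
&\text{from level $0$ to $1$, if $\chi\ne\varnothing$:}
 & v_\chi&\mapsto v_\chi-nm;\\
&\text{from level $h/2$ to $h/2+1$, if $\chi=0$:}
 & m&\mapsto m+(1-\nu)v_0/n;\\
&\text{from level $h-1$ to $0$:}
 & v_j&\mapsto\nu^{-d_j}v_j\quad(0\le j\le r).
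\end{align*}
If $m=(1-\nu^L)/n$ and $v_j=\nu^{t_j}$ at the start of a tick, these
substitutions perform the three parts of the tick. This gives values to the
variables along any run.

A \emph{form} at a stage is a linear combination of its variables. The
coefficients are Laurent polynomials in $\eps$ over $\Q$, chosen independently
of $\theta$. The substitutions are invertible, and we use them to transport
forms between adjacent stages. Congruences between forms refer to the numerical
values of their coefficients in $A$. In this sense the substitutions and their
inverses are defined over $A$ and are the identity modulo $n$.

At each stage, $v_j$ has a \emph{window} of integers $[\alpha_j,\beta_j]$. The
window of $v_*$ is always $[1,h]$, as are all windows at level $0$. For
$0\le j\le r$, the window of $v_j$ at $(e,l)$ is $[\alpha(l),\beta(l)]$, defined
as follows. Put $\Delta=2hd_j$ and choose integers with
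\begin{gather*}
\alpha(0)=1,\quad\alpha(1)=-4,\quad\alpha(2)=-h-1,\quad
\alpha(h-1)=2-\Delta,\quad\alpha(h)=1-\Delta,\\
1\le\alpha(l)-\alpha(l+1)\le6\qquad(2\le l\le h-1).
\end{gather*}
This is possible because $h-3\le\Delta-h-3\le6(h-3)$. Let
\[
\beta(l)=\begin{cases}h+4l&\text{if }0\le l\le h/2\\
3h-4(1+d_j)(l-h/2)&\text{if }h/2\le l\le h.\end{cases}
\]
Then $\alpha(l)<\beta(l)$ for all $l$. The interval
$[\alpha(h),\beta(h)]=[1-\Delta,h-\Delta]$ is the window at the next control
state, transported to level $h-1$.

A \emph{probe} $g$ consists of a stage $s(g)$ and a form
$\xi_g=m\pm\eps^iv_j$ at that stage, where $j\in\{*,0,\dots,r\}$ and
$i\in[\alpha_j,\beta_j]$. Its \emph{type} is $(\pm,j)$. List all probes in pairs
differing only in sign, repeating pairs so that every stage has the same number
of them. Then repeat one \emph{extra} pair at $(e,2)$ for each signalling move
$e$. From now on, probes are entries of this list.

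\smallskip\noindent\emph{Coordinates.}
A \emph{coordinate} $z$ assigns a form $z(s)$ to each stage $s$. There will be
one coordinate $b^a$ for each type $a$, and two coordinates $y^g,\bar y^g$ for
each probe $g$; these last have the type of $g$.

For $a=(\pm,j)$, let $b^a=m\pm\eps^{\alpha_j+1}v_j$ at levels other than $1$ and
$h-1$. At levels $1$ and $h-1$, transport $b^a$ from the adjacent control state.
In every case the exponent attached to $v_j$ lies in its window.

At a control state put $\pi_j=v_j$ for $0\le j\le r$ and
$\pi_\varnothing=nm-\sum_{j=0}^rv_j$. At level $1$ put $u_j=v_j$ and
$u_\varnothing=-\sum_{j=0}^rv_j$. For a move $(\sigma,\chi')$ we then have
\begin{equation}\label{pi}
\pi_\chi-u_\chi=[\chi=\chi']\,nm,\qquad
\sum_\chi\pi_\chi=nm,\qquad\sum_\chi u_\chi=0 .
\end{equation}
For a probe $g$ of type $a$, let $y^g=3b^a$ at all stages, except as follows.
\begin{itemize}
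\item If $s(g)$ has level $h-1$, then $y^g=3\delta b^a$ at every stage of level
$h-1$.
\item If $s(g)=(e,1)$ with $e=(\sigma,\chi)$, then for every move $e'$,
\begin{align*}
y^g(e',h-1)&=3\delta b^a+[e'\text{ ends at }\sigma]\,(1-\eps^h)\pi_\chi,\\
y^g(e',1)&=(3-2[e'=e])\,b^a
 +[e'\text{ starts at }\sigma]\,\delta^{-1}(1-\eps^h)u_\chi .
\end{align*}
Here $\pi_\chi$ is transported back from $\sigma$.
\end{itemize}
Finally, let
\begin{equation}\label{twin}
\bar y^g(s)=y^g(s)+[s=s(g)]\,\theta\xi_g .
\end{equation}

A coordinate $z$ of type $a$ satisfies $z(s)\equiv\kappa\,b^a(s)\pmod n$, where
the \emph{weight} $\kappa$ is defined as follows. The weight of $b^a$ is $1$.
The weight of $y^g$ is $3\gamma^2$ if $s$ has level $h-1$ and $s(g)$ has level
$1$ or $h-1$; it is $1$ if $s=s(g)$ has level $1$; and it is $3$ otherwise. The
weight of $\bar y^g$ is that of $y^g$ plus $[s=s(g)]$.

Along a legal run we have $m\ge1/(2n)$ and $0<\eps^{\alpha_j}v_j\le\eps$. Also
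$u_\chi=O(\nu)=O(\delta^2)$, and $\pi_\chi\ge u_\chi$ by (\ref{pi}). Hence, for
large $\theta$, all coordinates take positive values along all legal runs.

\smallskip\noindent\emph{One term of the recurrence.}
Call a form $w$ \emph{tame} if
\[
w=C_wm+\sum_{j\in\{*,0,\dots,r\}}w_jv_j,
\]
where $C_w$ is a positive rational constant and $w_j$ involves only powers of
$\eps$ with exponent in $[\alpha_j+1,\beta_j+h+5]$.

\begin{lem}\label{step}
For each coordinate $z$, of type $a$, and each stage $s$, there is a tame form
$w(z,s)\equiv b^a(s)\pmod{2c^2}$ such that, for all consecutive stages
$s^-,s,s^+$,
\begin{equation}\label{stepeq}
z(s^-)-\delta z(s^+)=E\,w(z,s),\qquad
E:=(\kappa^--\gamma^2\kappa^+)\,\theta^\iota\ge0 .
\end{equation}
Here $\kappa^\pm$ is the weight of $z$ at $s^\pm$, and $\iota=1$ if
$z=\bar y^g$ with $s(g)=s^-$, while $\iota=0$ otherwise. If $s=(e,3)$ with $e$
halting, then $z(s^+)$ and $\kappa^+$ are to be replaced by $0$.
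\end{lem}

\begin{proof}
First let $s$ be a control state. The point here is that $w$ must not depend on
the choice of $s^\pm$. There are four cases.

If $z=b^a$, or if $z$ belongs to a probe whose level is not $1$ or $h-1$, take
$w=(1-\delta)b^a/(1-\gamma^2)$.

If $z=\bar y^g$ and $s(g)$ is a predecessor of $s$, the left side of
(\ref{stepeq}) is $[s^-=s(g)]\theta\xi_g$ and $E=[s^-=s(g)]\theta$. Take
$w=\xi_g$. It is tame because, for $j\ne*$, the window at $s(g)$ is transported
into $[2,h+16]$.

If $z\in\{y^g,\bar y^g\}$ and $s(g)$ is a successor of $s$, then by (\ref{pi})
the left side is $[s^+=s(g)]$ times
\[
(1-\eps^h)nm+2\delta b^a-[z=\bar y^g]\,\delta\theta\xi_g .
\]
Moreover $E$ is $[s^+=s(g)]$ times $2\gamma^2$ for $y^g$, and $[s^+=s(g)]$ times
$\gamma^2$ for $\bar y^g$. Let $w$ be the displayed form divided by $2\gamma^2$
or $\gamma^2$, respectively. It is tame because, apart from the term $nm$, all
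exponents lie in $[h-5,2h+3]$.

In all other cases the left side and $E$ both vanish, and we take $w=b^a$.

Now let $s=(e,l)$, so that $s^\pm$ are determined by $s$. Since $\kappa^-\ge1$,
$\kappa^+\le4$ and $\gamma\le1/6$, we have $E>0$, and (\ref{stepeq}) defines
$w$. We check the exponents in its two terms; below, $0\le j\le r$.

In $\theta^{-\iota}z(s^-)$, the coefficient of $m$ is a polynomial in $\eps$ of
degree at most $h$ with positive constant term. The coefficient of $v_j$ has
exponents in $[\alpha(l-1),\beta(l-1)+1]$, except that the lower bound is $-h$
when $l=2$. These exponents are allowed at $s$, because
\[
\alpha(l-1)>\alpha(l),\qquad -h>\alpha(2),\qquad\beta(l-1)\le\beta(l)+16 .
\]
Transport to $s$ may add terms $\eps^im$ with $1\le i\le h+1$ if $l=1$, and
terms $\eps^iv_0$ with $0\le i\le3h$ if $l=h/2+1$. These are also allowed.

In $z(s^+)$, the coefficient of $m$ has exponents in $[-1,h+2]$, and that of
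$v_j$ has exponents in $[\alpha(l+1)-2,\beta(l+1)]$ (after transport, if
$l=h-1$). Multiplication by $\delta\theta^{-\iota}$ raises exponents by $h$ or
$h+1$. The results are allowed at $s$, because
\[
\alpha(l+1)-2+h\ge\alpha(l)+1,\qquad\beta(l+1)\le\beta(l)+4 .
\]
If $l=h/2$, transport may add terms $\eps^iv_0$ with $h-1\le i\le4h+3$. These
are allowed since $\beta(h/2)=3h$. So $w$ is tame.

It remains to check the congruence. Either $w=b^a$, or (\ref{stepeq}) holds with
$E\ne0$ for some $s^\pm$. In the latter case $Ew\equiv Eb^a\pmod n$, and
(\ref{n}) gives $w\equiv b^a\pmod{2c^2}$.
\end{proof}

\begin{lem}\label{synth}
Let $s$ be a stage with $R$ probes, and let $w$ be a tame form at $s$ whose
coefficients lie in $2c^2A$. For large $\theta$ we can write
$w=\sum_{s(g)=s}\mu_g\xi_g$ with numbers
\[
\mu_g\in c^2\eps^{h+6}\Z,\qquad\mu_g=C_w/R+O(\eps).
\]
\end{lem}

\begin{proof}
The number $R$ is even and the $\xi_g$ sum to $Rm$. Choose $\mu\in c^2\eps^2\Z$
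so that $R\mu$ is within $O(\eps^2)$ of the coefficient of $m$ in $w$, and write
$w-\mu\sum\xi_g=\sum_j\omega_jv_j$, with $j\in\{*,0,\dots,r\}$. Then
$\omega_j=O(\eps^{\alpha_j+1})$. Also
$\omega_j\in2c^2\eps^{\beta_j+h+6}\Z$. Indeed
$\omega_j/(2c^2\eps^{\beta_j+h+6})$ lies in $A$ by hypothesis. By tameness it
is, up to an integer, an integer multiple of $\theta$ divided by a fixed
integer, so for large $\theta$ it is integral at the primes dividing $pq$.

We can now write $\omega_j=\sum_{i=\alpha_j}^{\beta_j}2\mu_{ij}\eps^i$ with
$\mu_{ij}\in c^2\eps^{h+6}\Z$ and $\mu_{ij}=O(\eps)$. To do so, choose the
$\mu_{ij}$ in order of increasing $i$, each time making the remainder as small
as possible. The remainder after step $i$ is $O(\eps^{i+h+6})$, and the last
remainder is $0$. Since $2\eps^iv_j=(m+\eps^iv_j)-(m-\eps^iv_j)$, adding
$\pm\mu_{ij}$ to the coefficients $\mu$ of one such pair of probes completes the
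proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{machine}]
Let $B$ be the sum of all the $b^a$ and all the $y^g$. At each stage, $B$ is $m$
times a polynomial in $\eps$ of degree at most $h$. This follows from
$b^{(+,j)}+b^{(-,j)}=2m$ and from (\ref{pi}), since all stages of level $1$ have
equally many probes.

Fix an integer $\Lambda$ greater than all the constants $C_{w(z,s)}$. For $z$ of
type $a$, the form $w(z,s)-\eps b^a(s)-2c^2\Lambda\eps B(s)$ is tame, has the
same constant as $w(z,s)$, and has coefficients in $2c^2A$. Apply Lemma
\ref{synth} to it at each stage, obtaining a number $\mu_{z,g}$ for every probe
$g$. By (\ref{twin}),
\[
w(z,s)=\eps b^a(s)+2c^2\Lambda\eps B(s)
 +\sum_{\text{all }g}\eps\mu_{z,g}\bigl(\bar y^g(s)-y^g(s)\bigr).
\]
The right side is a combination of the coordinates whose coefficients \emph{do
not depend on $s$}. Let these coefficients form row $z$ of a square matrix $W$.
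Its entries are $2c^2\Lambda\eps$ or $(2c^2\Lambda+1)\eps$ in the columns $b^a$,
$\eps(2c^2\Lambda-\mu_{z,g})$ in column $y^g$, and $\eps\mu_{z,g}$ in column
$\bar y^g$. For large $\theta$ they all lie between two positive constant
multiples of $\eps$. Let $S$ be the diagonal matrix with entries $1$ at the
$b^a$ and $c^2$ elsewhere. Then $WS^{-1}$ has entries in $\eps^{h+7}\Z$.

Given a legal run, let $z_k$ be the vector of values of the coordinates at time
$k$. If the run reaches $s_k=(e,3)$ with $e$ halting, set $z_{k+1}=0$ and stop.
Lemma \ref{step} gives
\[
z_{k-1}-\delta z_{k+1}=E_kWz_k,
\]
where $E_k$ is diagonal with nonnegative entries in $\gamma^4\Z$. Put
$Q=\delta^{-1/2}=\gamma^{-1}\theta^{h/2}$ and $M=c\gamma^4QWS^{-1}$, and define
\[
(x_k,D_k)=\begin{cases}
(Q^{-k}Sz_k,\ \gamma^{-4}SE_k)&\text{if $k$ is odd}\\[2pt]
(cQ^{-k}Sz_k,\ c^{-2}\gamma^{-4}SE_k)&\text{if $k$ is even.}
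\end{cases}
\]
Then $x_{k-1}-x_{k+1}=D_kMx_k$. The matrices $D_k$ are integral. This needs
checking only at $b^a$ for even $k$. There $s_k$ does not have level $3$, so the
entry of $E_k$ is $1-\gamma^2\in c^2\gamma^4\Z$. The entries at $b^a$ are always
positive, so $D_k\ne0$. We have thus obtained a rational solution, which
terminates exactly when the run halts. Clearly $x_0$ and $x_1$ are computable
from the initial configuration.

For large $\theta$, the entries of $M$ lie in $c\,\theta^{-(h/2+8)}\Z$ and are
within constant factors of $\theta^{h/2-1}$. Define $K$ by
$(pq)^K=\theta^{h/2+8}$, and let $N$ be the largest multiple of $c$ which is at
most half the least entry of $M$. As $\theta\to\infty$, we have
$\lambda^K\to\infty$, the entries of $M$ are $O(N)$, and $\lambda^K=o(N)$ by
(\ref{h}). So we may fix $\theta$ such that $(M,M)$ is $N$-realizable.

Finally, suppose that the run does not halt. Only finitely many matrices $D_k$
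occur. The entry of $D_k$ at $b^a$ depends only on the parity of $k$. The
entries at $y^g$ and $\bar y^g$ depend only on $k\bmod h$, on the level of
$s(g)$, and on which of $s_{k-1},s_{k+1}$, if either, equals $s(g)$. Apart from
the extra probes, all stages have equally many probes. So the contribution to
$\tr D_k$ of all coordinates other than those of extra probes depends only on
$k\bmod h$. For an extra probe $g$, both entries of $E_k$ equal $3-3\gamma^2$,
except that the entry at $\bar y^g$ is $3-4\gamma^2$ if $s_{k+1}=s(g)$ and is
$(4-3\gamma^2)\theta$ if $s_{k-1}=s(g)$. These exceptions occur exactly at
levels $1$ and $3$ of signalling ticks.
\end{proof}

\subsection*{Undecidability and a transcendental rotation number}

To prove Theorem \ref{main}(\ref{undec}), apply Lemma \ref{timers} and
Propositions \ref{machine} and \ref{realize} to a universal counter machine. A
halting input gives a homeomorphism of finite order. Any other input gives a
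rotation number with an infinite continued fraction expansion.

For (\ref{trans}), take a counter machine which never halts, but repeatedly
replaces the value $\zeta$ of one counter by $2^\zeta$ and then signals. If this
is done by successive doubling, the number of steps before a signal is within
constant factors of the value just computed. By Lemma \ref{timers}, step $i$
begins at a tick asymptotic to $i^2/2$. Hence the ratio of consecutive
signalling ticks tends to infinity.

We obtain $f\in G_\lambda$ with $\rho=\rot(f)=[0;a_1,a_2,\dots]$, where $(a_k)$
is bounded and differs from the periodic sequence $(N\bar a_k)$ infinitely
often. The two sequences agree on intervals $k_1<k\le k_2$ with $k_1$ and
$k_2/k_1$ arbitrarily large. A classical argument of Maillet \cite{Maillet} now
applies. For such an interval, let
\[
\rho'=[0;a_1,\dots,a_{k_1},N\bar a_{k_1+1},N\bar a_{k_1+2},\dots].
\]
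Then $0<|\rho-\rho'|\le2^{1-k_2}$. The number $\rho'$ is the image of one of $h$
fixed quadratic irrationals under a matrix in $GL_2(\Z)$ with entries at most
$\exp(O(k_1))$. So its minimal polynomial has height
$H(\rho')\le\exp(O(k_1))$. If $\rho$ were algebraic of degree $d$, Liouville's
inequality \cite[Appendix A]{Bugeaud} would give a $C>0$ with
$|\rho-\rho'|\ge C\,H(\rho')^{-d}$ for all quadratic $\rho'\ne\rho$. This would
force $k_2=O(k_1)$, a contradiction. The proof of Theorem \ref{main} is
complete. \qed

\subsection*{The groups $F_\lambda$ and $T_\lambda$}

Let $F_\lambda$ be the group of piecewise linear homeomorphisms of $[0,1]$ with
slopes in $\lambda^\Z$ and breakpoints in $A$. Let $T_\lambda$ consist of the
elements of $G_\lambda$ which preserve $A/\Z$ and have their breakpoints there.
The same definitions make sense for integral $\lambda$, and $F_2$ is Thompson's
group $F$. We use a criterion of Bieri and Strebel \cite[Theorem A4.1]{BS}: two
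intervals with endpoints in $A$ are related by a piecewise linear homeomorphism
with slopes in $\lambda^\Z$ and breakpoints in $A$ if and only if their lengths
differ by an element of $(p-q)A$.

For $f\in G_\lambda$, call an integer $\ell>0$ a \emph{denominator} of $f$ if
$t\mapsto\ell\widetilde f(t/\ell)$ has integer breakpoints and takes an integer
value at $0$. This map then preserves $A$. If $p-q=1$, the criterion provides a
homeomorphism $[0,\ell]\to[0,1]$, which can be found by a search, conjugating
the induced map of $\R/\ell\Z$ into $T_\lambda$. This gives a negative answer to
\cite[Question 4]{BHM}.

\begin{cor}
Let $\lambda=(q+1)/q$ with $q\ge2$. No algorithm decides whether an element of
$T_\lambda$ has finite order. The rotation numbers of elements of $T_\lambda$
include all quadratic irrationals in $(0,1)$ and a transcendental number.
\end{cor}

It was shown in \cite{BHM} that $F_{3/2}$ does not embed into $F$, and
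\cite[Question 2]{BHM} asks which $F_\lambda$ do. We follow the method used
there, which rests on a theorem of Hyde and Moore.

\begin{thm}\cite{HM}\label{obstruction}
Let $g_1,g_2$ be increasing piecewise linear homeomorphisms of $[0,1]$ such that
$s<g_1(s)<g_2(s)<g_1g_2(s)=g_2g_1(s)$ for some $s$. Consider the homeomorphism of
the circle $[s,g_2(s))$ which sends $t$ to the point of $[s,g_2(s))$ in the
$g_2$-orbit of $g_1(t)$. If its rotation number is irrational, then
$\langle g_1,g_2\rangle$ does not embed into $F$.
\end{thm}

\begin{cor}
For rational $\lambda>1$, the group $F_\lambda$ embeds into $F$ if and only if
$\lambda$ is an integer.
\end{cor}

\begin{proof}
The embeddings for integral $\lambda$ are due to Brin and Guzm\'an \cite{BG}.
Otherwise, take $f\in G_\lambda$ with irrational rotation number, a lift with
$0<\widetilde f(0)<1$, and a denominator $\ell$. Choose
$s\in A\cap(\frac14,\frac12)$ and $\ell'=(p-q)\ell(pq)^{-i}<\frac18$. On
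$[s,s+\ell']$ define
\[
g_1(t)=s+\ell'\,\widetilde f\Bigl(\frac{t-s}{\ell'}\Bigr),\qquad g_2(t)=t+\ell'.
\]
These maps have breakpoints in $A$ and values in $(0,1)$, and they move both
endpoints by elements of $(p-q)A$. By the Bieri--Strebel criterion they extend
to elements of $F_\lambda$. The circle homeomorphism in Theorem
\ref{obstruction} is then conjugate to $f$.
\end{proof}

\subsection*{Remarks and questions}

The homeomorphisms in Theorem \ref{main}(\ref{trans}) and (\ref{undec}) have a
very large number of breakpoints, which we have not tried to reduce. They are
therefore consistent with the experiments in \cite{BHM}, which concern maps with
two breakpoints. Our arguments leave the following questions open.

\begin{question}
What is the least number of breakpoints of an element of $G_{3/2}$ with
transcendental rotation number?
\end{question}

\begin{question}
Can an element of $G_\lambda$ have a rotation number which is algebraic of
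degree at least $3$?
\end{question}

\begin{question}
Is it undecidable whether an element of $T_{p/q}$ has finite order when $q\ge2$
and $p-q\ge2$?
\end{question}

\end{document}
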